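\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theoalph}{Theorem}
\renewcommand{\thetheoalph}{\Alph{theoalph}}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemm}[prop]{Lemma}
\newtheorem*{keylemma}{Key Lemma}

\newcommand{\partn}[1]{\smallskip\noindent\textbf{#1.}}
\newcommand{\sC}{\mathscr{C}}
\newcommand{\hV}{\widehat{V}}
\newcommand{\hW}{\widehat{W}}
\newcommand{\hU}{\widehat{U}}
\newcommand{\hg}{\widehat{g}}
\newcommand{\tW}{\widetilde{W}}
\newcommand{\tF}{\widetilde{F}}
\newcommand{\tD}{\widetilde{D}}
\newcommand{\tc}{\tilde{c}}
\newcommand{\ta}{\tilde{\alpha}}
\newcommand{\e}{\varepsilon}
\newcommand{\Jcon}{J_{\mathrm{con}}}
\newcommand{\Sqrt}{\mathrm{SqrtShrink}}
\newcommand{\Shr}{\mathrm{Shrink}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\HD}{HD}

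\begin{document}

\title[The square root threshold]{Statistical properties of rational maps: the square root threshold for shrinking of components}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider a rational map for which the components of the $n$-th preimage of a small ball shrink faster than $\exp(-A\sqrt n)$, for every $A$.
We prove that it has a unique conformal measure of minimal exponent, and a unique absolutely continuous invariant probability measure, which is mixing and satisfies the Central Limit Theorem.
For each $a\in(\frac12,1]$, stretched exponential shrinking with exponent $a$ is equivalent to the existence of such a measure with stretched exponential decay of correlations of the same exponent.
The case $a=1$ is the theorem of Przytycki and Rivera-Letelier on Topological Collet-Eckmann maps.

The threshold is sharp. For every $A$ there is a polynomial whose components shrink at the rate $\exp(-A\sqrt n)$ and that has no invariant probability measure absolutely continuous with respect to a conformal measure.
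\end{abstract}

\maketitle

\section{Introduction}

Let $f$ be a rational map of degree at least~$2$ and let $J$ be its Julia set.
Przytycki and Rivera-Letelier showed in~\cite{PRL07} that, if preimage components of small balls shrink exponentially, then $f$ has a canonical conformal measure and an absolutely continuous invariant measure with strong statistical properties.
In this paper we find how much shrinking is needed for such an invariant measure to exist.

\subsection{Shrinking conditions}
Given $r_0>0$, let $\Theta(n)$ be the supremum of the diameters of the connected components of $f^{-m}(B(x,r_0))$, over all $x\in J$ and $m\ge n$.
We consider the following conditions, each of which is required for some $r_0>0$.

\smallskip\noindent
$\Sqrt$: \emph{$\ln\Theta(n)/\sqrt n\to-\infty$ as $n\to\infty$.}

\smallskip\noindent
$\Shr(a)$, for $a\in(0,1]$: \emph{there are $C,\gamma>0$ such that $\Theta(n)\le C\exp(-\gamma n^a)$.}

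\smallskip
Condition $\Shr(1)$ is equivalent to the Topological Collet-Eckmann (TCE) condition~\cite{PRS}.
For $a>\frac12$ we have the implications $\Shr(a)\Rightarrow\Sqrt\Rightarrow\Shr(\frac12)$.

\subsection{Conformal measures}
By a \emph{conformal measure of exponent $t$} we mean a Borel probability measure $\mu$ on $J$ with $\mu(f(U))=\int_U|f'|^t\,d\mu$ whenever $f$ is injective on the Borel set $U$.
A point $x\in J$ is \emph{conical} if for some $r>0$ and infinitely many $n$ the component of $f^{-n}(B(f^n(x),r))$ containing $x$ is mapped injectively by $f^n$.
The set of conical points is denoted by $\Jcon$.

\begin{theoalph}\label{t:A}
A rational map satisfying $\Sqrt$ has exactly one conformal measure $\mu$ of minimal exponent.
Both this exponent and the Hausdorff dimension of $\mu$ are equal to $\HD(J)$.
The measure $\mu$ is ergodic, has no atoms and is carried by $\Jcon$.
\end{theoalph}

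\subsection{Invariant measures and their statistical properties}

\begin{theoalph}\label{t:B}
If $f$ satisfies $\Sqrt$, then exactly one invariant probability measure $\nu$ is absolutely continuous with respect to $\mu$.
It is mixing, and its density has a positive essential infimum.
\end{theoalph}

We say that an invariant probability measure $\nu$ on $J$ \emph{mixes with exponent $a$} if there are $C,\gamma>0$ such that, for every bounded measurable $\varphi$, every Lipschitz $\psi$ and every $n\ge1$,
\begin{equation}\label{e:mixing}
\left|\int(\varphi\circ f^n)\,\psi\,d\nu-\int\varphi\,d\nu\int\psi\,d\nu\right|
\le C\|\varphi\|_\infty\|\psi\|_{\mathrm{Lip}}\exp(-\gamma n^a).
\end{equation}

\begin{theoalph}\label{t:C}
If $f$ satisfies $\Sqrt$, then $\nu$ mixes with exponent $\frac12$, and with exponent $a$ whenever $f$ satisfies $\Shr(a)$.
For every Lipschitz $\psi$ with $\int\psi\,d\nu=0$, the sums $n^{-1/2}\sum_{j<n}\psi\circ f^j$ converge in law to a centered normal distribution, which is degenerate only if $\psi$ is a coboundary in $L^2(\nu)$.
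\end{theoalph}

\subsection{Converse and sharpness}
Above the threshold, the rate of mixing determines the rate of shrinking.

\begin{theoalph}\label{t:D}
Let $a\in(\frac12,1]$.
Suppose that a rational map has an invariant probability measure that mixes with exponent $a$ and has, with respect to some conformal measure, a density with positive essential infimum.
Then the map satisfies $\Shr(a)$.
\end{theoalph}

\begin{theoalph}\label{t:E}
There are real polynomials of degree~$4$ of each of the following kinds.
\begin{enumerate}
\item[1.] Given $A>0$, one with $\Theta(n)\le C\exp(-A\sqrt n)$, for which no invariant probability measure is absolutely continuous with respect to any conformal measure.
\item[2.] Given $a\in(\frac12,1)$, one that satisfies $\Shr(a)$, but not $\Shr(b)$ for any $b>a$.
\end{enumerate}
\end{theoalph}

Condition $\Sqrt$ asks for the bound in part~1 for every $A$.
Thus no single value of $A$ is enough in Theorem~\ref{t:B}.
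The maps in part~2 are not TCE, and by Theorems~\ref{t:C} and~\ref{t:D} their best mixing exponent is exactly $a$.
We make no claim that the hypotheses of Theorems~\ref{t:A} and~\ref{t:D} are optimal.

\subsection{Strategy}
We use the inducing scheme of~\cite{PRL07}.
There the exponential rate is used to construct nice couples, and to beat the number of ``bad pull-backs'', which can grow exponentially.
Both arguments break down at subexponential rates.

We replace them with one estimate, on chains of critical pull-backs whose size may be increased at each step (\S\ref{s:chains}).
Such a chain is cut into blocks.
A block of duration $\tau$ loses a factor $\exp(O(\sqrt\tau))$, which accounts for distortion, combinatorial choices and the change of scale at its end.
It gains a factor $\Theta(\tau)$, and this is where the threshold comes from.
The estimate gives nice couples (\S\ref{s:nice}) and the Key Lemma (\S\ref{s:key}).
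Theorems~\ref{t:A}--\ref{t:D} are proved in~\S\ref{s:measures}.

The examples (\S\ref{s:examples}) have return maps of larger and larger periods $T$ that are close to quadratic polynomials with Cantor Julia sets.
A pull-back of order $n$ that follows one of them has size about $\exp(-T-n/T)$, up to constants in the exponent.
This is largest when $T\approx\sqrt n$.

\subsection{Notes and references}
For $a=1$, Theorems~\ref{t:A}--\ref{t:D} reduce to Theorems A--D of~\cite{PRL07}.
The closest later work is that of Rivera-Letelier and Shen~\cite{RS}, which extends the existence results of Graczyk and Smirnov~\cite{GS}.
They obtain super-polynomially mixing measures for backward contracting maps that are expanding away from critical points.
They also give a general tail estimate for maps with nice couples, in terms of the rate of shrinking and a second quantity, the ``badness exponent''.
Here only a rate of shrinking is assumed.
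Theorem~\ref{t:E} shows that super-polynomial shrinking alone is not enough.
For interval maps, stretched exponential mixing was obtained in~\cite{BLvS} from the growth of derivatives at critical values.

Several tools are borrowed.
The decreasing radii in~\S\ref{s:chains} are Przytycki's shrinking neighborhoods~\cite{P98}, indexed here by the rank of a return instead of its time.
The construction of nice couples from backward contraction comes from~\cite{R07,PRL07}.
The recursion on children in~\S\ref{ss:bad} is modeled on~\cite{RS}, and~\S\ref{ss:whitney} is a form of the Whitney argument of~\cite{PRL11}.
The test functions in~\S\ref{ss:converse} go back to an argument of Keller, see~\cite{NS}; the passage from derivatives to diameters is done in~\cite{PRS} for exponential rates.

Maps without absolutely continuous invariant probability measures were constructed in~\cite{Jo,HK} on the interval and in~\cite{BT} in the plane.
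What is new in Theorem~\ref{t:E} is the rate of shrinking.
Its proof combines the idea of~\cite{Jo,HK} with the annuli of Branner and Hubbard~\cite{BH} and with the discontinuity of Hausdorff dimension at non-recurrent parameters, see~\cite{R01}.

\section{Preliminaries}\label{s:prelim}
Distances and derivatives are spherical, except in~\S\ref{s:examples}.
The letter $C$ stands for a constant that may change from line to line.
Let $\sC$ be the set of critical points in $J$, and put $N=\#\sC$ and $M=\max\{2,\sup|f'|\}$.
We allow critical points to be mapped to each other.
A \emph{pull-back of $V$ of order $n$} is a component of $f^{-n}(V)$.
It is \emph{univalent} if $f^n$ is injective on it.
There is $r_K>0$ such that Koebe's estimates hold, up to uniform constants, for all inverse branches of iterates of $f$ on balls of radius at most $r_K$, see~\cite[\S2.4]{PRL07}.

\subsection{Critical recurrence}
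Fix a small $r_1\in(0,1/e)$.
If $W$ is a simply-connected open set meeting $J$ with $\diam W\le r_1$, then each component of $f^{-1}(W)$ is small and simply-connected.
It contains at most one critical point, and that point is in $\sC$.
The next lemma is from~\cite{P93}.

\begin{lemm}\label{l:rec}
There is $\kappa>0$ such that, for $c\in\sC$ and $s\le r_1$, two visits of an orbit to $B(c,2s)$ are at least $\kappa\ln(1/s)$ iterates apart.
\end{lemm}
\begin{proof}
If they are $n$ iterates apart, then $f^n(B(c,4s))$ meets $B(c,2s)$ and has diameter at most $CM^ns^2$.
As $c\in J$, the map $f^n$ cannot send $B(c,4s)$ into itself, so $CM^ns^2\ge s$.
\end{proof}

If $\tau\ge1$ and $\tau'\ge\tau+\kappa\sqrt\tau$, then $\sqrt{\tau'}-\sqrt\tau\ge\kappa/(1+\sqrt{1+\kappa})$. Hence
\begin{equation}\label{e:count}
1\le\tau_1<\dots<\tau_l\le\tau\ \text{ and }\ \tau_{j+1}-\tau_j\ge\kappa\sqrt{\tau_j}
\quad\text{imply}\quad l\le C\sqrt\tau.
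\end{equation}

\begin{lemm}\label{l:degree}
Let $W$ be a pull-back of order $m\ge1$ of a ball centered in $J$.
Suppose that $\diam f^{m-i}(W)\le\min\{r_1,e^{-\sqrt i}\}$ for $0\le i<m$.
Then $W$ is simply-connected, at most $C\sqrt m$ of the sets $W,\dots,f^{m-1}(W)$ contain a critical point, and $f^m|_W$ has degree at most $\exp(C\sqrt m)$.
\end{lemm}
\begin{proof}
If $1\le i<i'\le m$ and both $f^{m-i}(W)$ and $f^{m-i'}(W)$ contain $c\in\sC$, then $i'-i\ge\kappa\sqrt i$ by Lemma~\ref{l:rec}.
Apply~\eqref{e:count} to each $c$.
\end{proof}

\subsection{First consequences of shrinking}\label{ss:first}
Suppose that $f$ satisfies $\Sqrt$.
Let $\e(s)$ be the supremum of the diameters of all pull-backs of balls of radius $s$ centered in $J$.
If $M^ns\le r_0$, then $B(x,s)$ is contained in a pull-back of $B(f^n(x),r_0)$ of order $n$, so $\e(s)\le\Theta(n)$.
Thus
\begin{equation}\label{e:eps}
\sum_{j}\e(2^{-j})^t<\infty\quad\text{for every }t>0,
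\end{equation}
where $j$ runs over the integers with $2^{-j}\le r_0$.
In particular we can reduce $r_0$ so that $r_0\le r_K$ and $\Theta(n)\le\min\{r_1,e^{-\sqrt n}\}$ for all $n\ge0$.
Lemma~\ref{l:degree} then applies to all pull-backs of small balls centered in $J$.

Along orbits in $J$ that avoid a given neighborhood of $\sC$, the pull-backs of a small ball are univalent and shrink uniformly.
So $f$ is \emph{expanding away from $\sC$}: it is uniformly expanding on the set of such orbits.
If $\sC$ is empty, then $f$ is hyperbolic and Theorems~\ref{t:A}--\ref{t:C} are classical.
We therefore assume $\sC\ne\emptyset$ in their proofs.

\subsection{Nice couples}\label{ss:couples}
We recall some notions from~\cite[\S4]{PRL07}.
Let $V=\bigcup_{c\in\sC}V^c$ and $\hV=\bigcup_{c\in\sC}\hV^c$, where $V^c$ and $\hV^c$ are small simply-connected neighborhoods of $c$ with $\overline{V^c}\subset\hV^c$.
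If
\begin{equation}\label{e:nice}
f^n(\partial V\cup\partial\hV)\cap\overline{\hV}=\emptyset\quad\text{for every }n\ge1,
\end{equation}
then $(\hV,V)$ is a \emph{nice couple}.
A pull-back of $\hV$ of positive order that meets $V$ is then contained in $V$.
For a pull-back $W$ of $V$ we write $m_W$ for its order, and $\hW$ for the pull-back of $\hV$ of that order containing it.
Let $K(V)$ be the set of points that never enter $V$.
Each component $U$ of its complement is a pull-back of $V$, and $\hU$ is univalent.

An integer $m\ge1$ is a \emph{good time} of $z\in V$ if $f^m(z)\in V$ and the pull-back of $\hV$ of order $m$ containing $z$ is univalent.
The \emph{canonical induced map} $F\colon D\to V$ sends each point with a good time to its iterate at the first good time.
Let $J(F)$ be the set where all iterates of $F$ are defined; it is contained in $\Jcon$.
The components of the domain of $F^n$ are the \emph{cylinders of depth $n$}.
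The cylinders are precisely the pull-backs $W\subset V$ of $V$ of positive order for which $\hW$ is univalent.
On cylinders of depth $n$ the map $F^n$ has uniformly bounded distortion, and it expands exponentially in $n$.

\subsection{Quoted results}
The numbering of statements from~\cite{PRL07} is that of the preprint of March 2006.

\partn{Q1}
The least exponent $h>0$ of a conformal measure exists.
It equals $\HD(\Jcon)$, and also the \emph{hyperbolic dimension} of $f$, which is the supremum of the dimensions of its uniformly expanding invariant sets \cite{Su,DU,P93,McM}.

\partn{Q2}
Suppose a conformal measure $\mu$ satisfies $\mu(\Jcon)>0$.
Then its exponent is $h$, and it is the only conformal measure of that exponent.
It is non-atomic, ergodic and carried by $\Jcon$, and it admits at most one absolutely continuous invariant probability measure.
This is \cite[Proposition~B.1]{PRL07} applied to $\mu|_{\Jcon}$; see also~\cite[Theorem~5.1]{McM}.

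\partn{Q3}
Suppose $f$ is expanding away from $\sC$ and $(\hV,V)$ is a nice couple.
Then $\HD(K(V)\cap J)<h$, and there are $\alpha\in(0,h)$ and $C$ such that for every ball $B$ we have $\sum_{U\subset B}(\diam U)^\alpha\le C(\diam B)^\alpha$.
The sum is over the components $U$ of the complement of $K(V)$; see \cite[Lemmas~6.2 and~6.3]{PRL07}.
Clearly $\alpha$ can be increased.

\partn{Q4}
Consider a Young tower over a full-branched map with a finite reference measure.
Assume that the logarithm of the Jacobian is, on each branch and uniformly, Lipschitz for the metric $\beta^{s}$, where $s$ is the separation time and $\beta<1$.
If the height $R$ is integrable and its values have greatest common divisor~$1$, then the tower has a mixing invariant probability measure whose density is bounded above and away from zero~\cite{Y}.
If the measure of $\{R\ge n\}$ is $O(\exp(-\gamma n^a))$ with $a\in(0,1]$, then~\eqref{e:mixing} holds on the tower, with a possibly smaller $\gamma$, for $\psi$ Lipschitz in the metric $\beta^s$.
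That the exponent $a$ is preserved is due to Gou\"ezel~\cite{Go}; see also~\cite{KKM}.

\section{Chains of children}\label{s:chains}
In \S\S\ref{s:chains}--\ref{s:key} the map $f$ satisfies $\Sqrt$.
This section contains the main estimate, Proposition~\ref{p:chains}.
We need some definitions to state it.

Let $c\in\sC$ and $s\le r_0/2$.
List the pairs $(g,c')$ with $g\ge1$, $c'\in\sC$ and $f^g(c')\in B(c,2s)$, in non-decreasing order of $g$.
The position $i\ge1$ of a pair in this list is its \emph{rank}.
By Lemma~\ref{l:rec},
\begin{equation}\label{e:rank}
i\le N\left(1+\frac{g}{\kappa\ln(1/s)}\right).
\end{equation}
For $i\ge0$ put $B_i=B\bigl(c,s(1+\frac1{i+1})\bigr)$.
Suppose that the pair $(g,c')$ of rank $i$ satisfies $f^g(c')\in B_i$, and that the pull-back of $B_{i-1}$ of order $g-1$ containing $f(c')$ is univalent.
Then the pull-back $Y$ of $B_i$ of order $g$ containing $c'$ is the \emph{child of $(c,s)$ of rank $i$}.
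The degree of $f^g|_Y$ is at most $\deg f$.

A \emph{chain} consists of pairs $(c_j,s_j)$, for $0\le j<k$, and of a child $Y_{j+1}$ of each $(c_j,s_j)$.
We write $g_j$, $i_j$, $\sigma_{j+1}$ and $c_{j+1}$ for the order, rank, diameter and critical point of $Y_{j+1}$.
We require that $\sigma_j\le s_j$ for $0<j<k$, so that $Y_j\subset B(c_j,s_j)$.
The \emph{duration} of the chain is $g_0+\dots+g_{k-1}$, and its \emph{weight} is
$$\Phi=\sigma_k\prod_{0<j<k}\frac{\sigma_j}{s_j}.$$

\begin{prop}\label{p:chains}
For every $A>0$ there are $\rho_A,C_A>0$ such that every chain with all $s_j\le\rho_A$ satisfies
$$\Phi\le C_A\,\e(s_0)^{1/2}\prod_{0\le j<k}(2i_j)^{-A}.$$
\end{prop}

The proof is in~\S\ref{ss:blocks}, after two lemmas.

\subsection{Children and critical pull-backs}

\begin{lemm}\label{l:child}
Suppose that $f^m(z)\in B(c,s)$ and that the pull-back of $B(c,s)$ of order $m$ containing $z$ is not univalent.
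Then $(c,s)$ has a child of some order $g\le m$ that contains $f^{m-g}(z)$.
\end{lemm}
\begin{proof}
Consider the ranks $i$ whose pair $(g,c')$ has $g\le m$ and is such that $c'$ lies in the pull-back of $B_i$ of order $g$ containing $f^{m-g}(z)$.
By hypothesis there is one; take the least.
If the pull-back of $B_{i-1}$ of order $g-1$ along the orbit of $z$ were not univalent, there would be a critical point in a pull-back of $B_{i-1}$ of order less than $g$ along this orbit.
The corresponding pair has rank $i'<i$, and $B_{i-1}\subset B_{i'}$.
This contradicts the minimality of $i$.
\end{proof}

\begin{lemm}\label{l:weight}
There is $C_1$ such that every chain of duration $m$ satisfies
$$\Phi\le\min\{\Theta(m),\e(s_0)\}\prod_{0\le j<k}(2i_j)^{C_1}.$$
\end{lemm}
\begin{proof}
Let $Y$ be a child of $(c,s)$ of rank $i$ and order $g$.
The radii of $B_{i-1}$ and $B_i$ differ by $s/(i(i+1))$.
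So by Koebe's theorem $|(f^{g-1})'|\le(2i)^Cs/\diam f(Y)$ on $f(Y)$.
As $Y$ is a small connected set containing a critical point, $|f'|\le C\diam f(Y)/\diam Y$ on $Y$.
Hence $|(f^g)'|\le(2i)^{C_1}s/\diam Y$ on $Y$.

Given a chain, pull $B(c_0,s_0)$ back into $Y_1$, pull the resulting set back into $Y_2$, and so on.
We obtain a pull-back $W$ of $B(c_0,s_0)$ of order $m$ on which
$$|(f^m)'|\le\prod_j(2i_j)^{C_1}\frac{s_j}{\sigma_{j+1}}=\frac{s_0}{\Phi}\prod_j(2i_j)^{C_1}.$$
A path joining a preimage of $c_0$ in $W$ to $\partial W$ has an image of length at least $s_0$.
Thus $\diam W\ge\Phi\prod_j(2i_j)^{-C_1}$.
\end{proof}

\subsection{Proof of Proposition~\ref{p:chains}}\label{ss:blocks}
Put $m_j=g_0+\dots+g_{j-1}$ and $p_j=\ln(1/s_j)\ge1$.
The orbit of a point of the set $W$ in the last proof visits $B(c_j,s_j)$ at time $m_k-m_j$.
So Lemma~\ref{l:rec} gives
\begin{equation}\label{e:sep}
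m_{j'}-m_j\ge\kappa\min\{p_j,p_{j'}\}\quad\text{if }j<j'<k\text{ and }c_j=c_{j'}.
\end{equation}

\partn{1}
We cut $[0,k)$ into consecutive blocks $[b,b')$, the first one with $b=0$.
Given $b$, let $b'$ be the least $j\in(b,k)$ with $p_j^2\le m_j-m_b$, and let $b'=k$ if there is none.
Fix a block, and put $\tau_j=m_j-m_b$ and $\tau=\tau_{b'}$.
We claim that, for a constant $C_2$ depending only on $f$,
\begin{equation}\label{e:block}
\sum_{b\le j<b'}\ln(2i_j)\le C_2\sqrt\tau.
\end{equation}

For $b\le j<b'$ we have $p_j\ge\max\{1,\sqrt{\tau_j}\}$.
By~\eqref{e:sep} and~\eqref{e:count}, the block has at most $C\sqrt\tau$ indices.
By~\eqref{e:rank} it remains to bound the sum of the numbers $\ln(1+g_j/(\kappa p_j))$.
If $g_j\le\tau_j$, such a number is at most $g_j/(\kappa\sqrt{\tau_j})$.
If $g_j>\tau_j$, it is at most $C\sqrt{g_j}$.
In both cases it is at most $C(\sqrt{\tau_{j+1}}-\sqrt{\tau_j})$, and these bounds add up to $C\sqrt\tau$.
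This proves~\eqref{e:block}.

\partn{2}
Each block is a chain.
The weight $\Phi$ is the product of the weights of the blocks and of the numbers $1/s_{b'}$ with $b'<k$.
By the definition of $b'$ we have $1/s_{b'}\le\exp(\sqrt\tau)$, where $\tau$ is the duration of the block that ends at $b'$.
Apply Lemma~\ref{l:weight} to each block.
In the first block bound the minimum by $(\Theta(\tau)\e(s_0))^{1/2}$, and in the others by $\Theta(\tau)^{1/2}$.
With~\eqref{e:block} this gives
$$\Phi\prod_j(2i_j)^A\le\e(s_0)^{1/2}\prod_{\text{blocks}}\Theta(\tau)^{1/2}\exp\bigl((1+(A+C_1)C_2)\sqrt\tau\bigr).$$
By $\Sqrt$, each factor of the last product is at most some $C_A$, and is at most~$1$ when $\tau$ is large.
Every block but the last has $\tau\ge p_{b'}^2\ge\ln^2(1/\rho_A)$.
So it suffices to take $\rho_A$ small. \qed

\section{Construction of nice couples}\label{s:nice}
Our first application of Proposition~\ref{p:chains} is the following.

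\begin{prop}\label{p:nice}
There are arbitrarily small radii $\delta(c)>0$, for $c\in\sC$, and a nice couple $(\hV,V)$, with the following properties.
\begin{enumerate}
\item[1.] For $c,c'\in\sC$, every pull-back of $B(c',\delta(c'))$ of positive order that meets $B(c,\delta(c))$ has diameter less than $\delta(c)/20$.
\item[2.] $B(c,\delta(c)/10)\subset V^c$ and $\hV^c\subset B(c,\delta(c)/4)$.
\end{enumerate}
\end{prop}
\begin{proof}
\partn{1}
By Koebe's theorem there is $L\ge2$ with the following property.
Let $W$ be a pull-back of $B(c',s)$ of positive order, with $Ls\le r_0$ and $\dist(W,\sC)\le40\diam W$.
Then the corresponding pull-back of $B(c',Ls)$ is not univalent.
Indeed, if it were, it would contain the $(80\diam W)$-neighborhood of $W$, and hence a critical point.

Choose $A$ with $2^A\ge40L$.
For small $\delta>0$ consider the chains with $s_0=L\delta$ and $s_j=40L\sigma_j$ for $0<j<k$.
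If all the radii of such a chain are at most $\rho_A$, then
$$\sigma_k=(40L)^{k-1}\Phi\le C_A\,\e(L\delta)^{1/2}.$$
By induction on $k$, this holds for all these chains when $\delta$ is small.
Let $\mathcal S$ consist of the pairs $(c,\delta)$ and of the pairs $(c_k,40\sigma_k)$ given by these chains.
Then all radii in $\mathcal S$ tend uniformly to $0$ with $\delta$.
Moreover, if $(c',s)\in\mathcal S$ and $Y$ is a child of $(c',Ls)$ with critical point $c''$, then $(c'',40\diam Y)\in\mathcal S$.
Choose $(c,\delta(c))\in\mathcal S$ with $2\delta(c)>\sup\{s:(c,s)\in\mathcal S\}$.

Suppose that a pull-back $W$ of order $m$ violates property~1, so that $\dist(W,c)\le40\diam W$.
By the choice of $L$ and Lemma~\ref{l:child}, a child $Y$ of $(c',L\delta(c'))$ of order $g\le m$ contains $f^{m-g}(W)$.
Let $c''$ be its critical point.
If $g<m$, we repeat the argument with the pull-back of $B(c'',40\diam Y)$ of order $m-g$ that contains $W$.
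We end with a child $Y\supset W$.
All these sets are small, so its critical point is $c$, and $(c,40\diam Y)\in\mathcal S$.
Hence $40\diam W<2\delta(c)$, a contradiction.

\partn{2}
Put $V_0=\bigcup_cB(c,\delta(c)/2)$.
We claim that the component of $\bigcup_{j=0}^nf^{-j}(V_0)$ containing $c$ lies in $B(c,\delta(c))$.
Assume this for smaller values of $n$, and let $X$ be a component of $\bigcup_{j=1}^nf^{-j}(V_0)$.
Let $g\ge1$ be least such that $f^g(X)$ meets $V_0$.
Then $f^g(X)$ is a connected subset of $\bigcup_{j=0}^{n-g}f^{-j}(V_0)$, so it lies in some $B(c',\delta(c'))$.
If $X$ meets $B(c,\delta(c))$, property~1 gives $\diam X<\delta(c)/20$.
The claim follows.
It follows also that each component of $\Omega=\bigcup_{j\ge1}f^{-j}(V_0)$ that meets $B(c,\delta(c))$ has diameter at most $\delta(c)/20$.

Form the union of $B(c,\delta(c)/10)$ and the components of $\Omega$ that meet it.
Let $V^c$ be this union with its holes filled in.
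Define $\hV^c$ in the same way from $B(c,\delta(c)/5)$.
Property~2 holds, $\overline{V^c}\subset\hV^c$, and the closure of $\hV$ lies in $V_0$.
The boundaries of $V$ and $\hV$ are disjoint from $\Omega$, which gives~\eqref{e:nice}.
\end{proof}

\section{Key Lemma}\label{s:key}
We now extend the Key Lemma of~\cite{PRL07} to maps satisfying $\Sqrt$.

\begin{keylemma}
If the radii in Proposition~\ref{p:nice} are small enough, then the canonical induced map $F\colon D\to V$ has the following properties.
\begin{enumerate}
\item[1.] $\HD((J\cap V)\setminus J(F))<h$.
\item[2.] For some $\alpha\in(0,h)$, the sum of $(\diam W)^\alpha$ over the components $W$ of $D$ is finite.
\end{enumerate}
\end{keylemma}

Parts~1 and~2 are proved in \S\ref{ss:bad} and \S\ref{ss:whitney}.

\subsection{Bad pull-backs}\label{ss:bad}
Suppose that $z\in V$ and $f^m(z)\in V$, with $m\ge1$, and that $z$ has no good time in $[1,m]$.
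We then call the pull-back of $\hV$ of order $m$ containing $z$ \emph{bad}.

\begin{lemm}\label{l:bad}
Let $t>0$.
If the radii $\delta(c)$ are small enough, then the sum of $(\diam\tW)^t$ over all bad pull-backs $\tW$ is finite.
\end{lemm}
\begin{proof}
\partn{1}
Let $\tW$ be a bad pull-back of order $m$, and let $z$ be as in the definition.
We attach a chain to $\tW$, together with times $m=n_0>n_1>\dots>n_k=0$.
Write $W_j(s)$ for the pull-back of $B(c_j,s)$ of order $n_j$ containing $z$.

Let $c_0$ be such that $f^m(z)\in V^{c_0}$, and put $s_0=\delta(c_0)/4$.
Then $W_0(s_0)\supset\tW$ is not univalent.
Suppose that $s_j\le\delta(c_j)/2$ and that $W_j(s_j)$ is not univalent.
Lemma~\ref{l:child} gives a child $Y_{j+1}$ of $(c_j,s_j)$ that contains $f^{n_{j+1}}(z)$, where $n_{j+1}=n_j-g_j$.
By Proposition~\ref{p:nice} we have $\sigma_{j+1}<\delta(c_{j+1})/20$, so $Y_{j+1}\subset V$.
If $n_{j+1}=0$, we stop.
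Otherwise $n_{j+1}$ is not a good time of $z$, so $W_{j+1}(\delta(c_{j+1})/4)$ is not univalent.
Put $s_{j+1}=2^{l_{j+1}}\sigma_{j+1}$, where $l_{j+1}\ge0$ is least such that $W_{j+1}(s_{j+1})$ is not univalent.
Then $s_{j+1}\le\delta(c_{j+1})/2$, and we continue.

\partn{2}
For $0<j<k$ we have
$$\diam W_j(\sigma_j)\le C\frac{\sigma_j}{s_j}\diam W_j(s_j).$$
This is trivial if $l_j\le1$.
For $l_j\ge2$ it follows from Koebe's theorem, since $W_j(s_j/2)$ is univalent.
Also $W_{j-1}(s_{j-1})\subset W_j(\sigma_j)$ for $0<j<k$, and $W_{k-1}(s_{k-1})\subset Y_k$.
Hence $\diam\tW\le C^k\Phi$.

\partn{3}
The chain is determined by $c_0$ and the integers $i_0,l_1,i_1,\dots,l_{k-1},i_{k-1}$.
At most $(\deg f)^k$ bad pull-backs have a given chain, since $f^{n_j}(\tW)\subset Y_j$ for $1\le j\le k$.
We have $\Phi\le\prod_j2^{-l_j}$.
If all $\delta(c)\le\rho_A$, we also have $\Phi\le C_A\prod_j(2i_j)^{-A}$.
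Taking the geometric mean of these bounds, the sum in the lemma is at most
$$NC_A^{t/2}\sum_{k\ge1}\Bigl(C^t\deg f\,\sum_{l\ge0}2^{-lt/2}\sum_{i\ge1}(2i)^{-At/2}\Bigr)^k.$$
Here $C$ depends only on $f$, so the series converges when $A$ is large.
\end{proof}

Fix a nice couple for which Lemma~\ref{l:bad} holds with $t=h/8$.
A point of $(J\cap V)\setminus D$ is eventually mapped into $K(V)\cap J$, or else it lies in bad pull-backs of arbitrarily large order.
Points of the first kind form a set of dimension less than $h$, by Q3.
Those of the second kind form a set of dimension at most $h/8$.
The set $(J\cap V)\setminus J(F)$ is a countable union of conformal images of subsets of $(J\cap V)\setminus D$.
This proves part~1.

\subsection{Proof of part~2}\label{ss:whitney}
Take $\alpha\in(h/2,h)$ as in Q3.
For a component $W$ of $D$, let $m\in[0,m_W)$ be largest such that $f^m(W)\subset V$.
Let $\tW$ be the pull-back of $\hV$ of order $m$ containing $W$; we say that $W$ \emph{belongs to} $\tW$.
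Either $m=0$ or $\tW$ is bad.
Moreover $\hW\subset\tW$, and $U=f^{m+1}(W)$ is a component of the complement of $K(V)$.
By Lemma~\ref{l:bad} it is enough to show that
\begin{equation}\label{e:contribution}
\sum_{W\text{ belongs to }\tW}(\diam W)^\alpha\le C(\diam\tW)^{h/8}.
\end{equation}

Let $Z\ne\emptyset$ be the set of critical values of $f^{m+1}|_{\tW}$.
By Lemma~\ref{l:degree}, both $\#Z$ and the number of sets $W$ with a given $U$ are at most $C\exp(C\sqrt m)$.
Fix $r_*\le r_0$ with $\e(r_*)<\dist(V,\partial\hV)$.
For each $U$ choose $y_U\in U\cap J$, and put
$$r_U=\min\bigl\{r_*,\max\{\diam U,\dist(y_U,Z)\}\bigr\}.$$

The inverse branch of $f^{m+1}$ that sends $U$ to $W$ extends univalently to $B(y_U,C^{-1}r_U)$, with values in $\tW$.
If $r_U\le\dist(y_U,Z)$, this follows from the choice of $r_*$.
Otherwise $r_U\le\diam U$, and by Koebe's theorem the ball is contained in $\hU$.
The branch has bounded distortion on $U$, so
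$$\diam W\le C\,\frac{\diam U}{r_U}\min\{\diam\tW,\e(r_U)\}.$$
The sets $U$ with $2^{-j-1}<r_U\le2^{-j}$ are each contained in one of $\#Z$ balls of radius $C2^{-j}$.
By Q3, the sum of $(\diam U/r_U)^\alpha$ over them is at most $C\#Z$.
Using~\eqref{e:eps}, the left side of~\eqref{e:contribution} is thus at most
$$Ce^{C\sqrt m}(\diam\tW)^{\alpha/2}\sum_j\e(2^{-j})^{\alpha/2}
\le Ce^{C\sqrt m}\,\Theta(m)^{h/8}(\diam\tW)^{h/8}.$$
By $\Sqrt$ the factor $e^{C\sqrt m}\Theta(m)^{h/8}$ is bounded. \qed

\section{Conformal and invariant measures}\label{s:measures}
Theorems~\ref{t:A}--\ref{t:C} are proved in \S\ref{ss:ABC}, along the lines of \cite[\S8]{PRL07}.
Theorem~\ref{t:D} is proved in \S\ref{ss:converse}.

\subsection{Proof of Theorems~\ref{t:A}, \ref{t:B} and~\ref{t:C}}\label{ss:ABC}
No point of $\sC$ is periodic, so some $\tc\in\sC$ has no critical iterated preimage.

\begin{lemm}\label{l:gcd}
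If the nice couple is small, then every $V^c$ contains cylinders that are pull-backs of $V^{\tc}$.
The orders of these cylinders have greatest common divisor~$1$.
\end{lemm}
\begin{proof}
Every large prime is the period of a repelling cycle that misses the critical orbits.
Take two such cycles, of different prime periods.
For each one, choose a backward orbit of $\tc$ converging to it.
Apart from its first point, this orbit stays away from $\sC$.
So if $\hV$ is small, all pull-backs of $\hV^{\tc}$ along it are univalent.
They accumulate on the cycle.
The set $V^c$ contains an iterated preimage of the cycle, and the corresponding iterate is injective near it.
Pulling back, we find cylinders in $V^c$ whose orders contain an arithmetic progression with difference the period of the cycle.
\end{proof}

Take a nice couple satisfying this lemma and the Key Lemma, and let $\mu$ be a conformal measure of exponent $h$.
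Its support is $J$, so $\mu(W)$ is comparable to $(\diam W)^h$ for every cylinder $W$.
Let $\tF\colon\tD\to V^{\tc}$ be the first return map of $F$ to $V^{\tc}$.
Write $\tF=f^R$, and define $J(\tF)$ as for $F$.

\partn{1}
Let $S_n(t)$ be the sum of $(\diam W)^t$ over the cylinders $W$ of depth $n$ such that $F(W),\dots,F^n(W)$ avoid $V^{\tc}$.
By Lemma~\ref{l:gcd} and bounded distortion, a definite proportion of the measure of each such cylinder reaches $V^{\tc}$ in a bounded number of further steps.
So $S_n(h)$ decays exponentially.
By the Key Lemma, $S_n(\alpha)\le C^n$.
By H\"older's inequality, $S_n(\ta)$ decays exponentially for some $\ta\in(\alpha,h)$.
Together with the Key Lemma, this gives
\begin{equation}\label{e:tilde}
\sum_{W\text{ component of }\tD}(\diam W)^{\ta}<\infty
\quad\text{and}\quad
\HD((J\cap V^{\tc})\setminus J(\tF))<h.
\end{equation}
Now $\HD(J\cap V^{\tc})=\HD(J)\ge h$ and $J(\tF)\subset\Jcon$.
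So $\HD(J(\tF))=\HD(J)=h$.

\partn{2}
Suppose that $\mu(V^{\tc}\setminus\tD)>0$.
By bounded distortion, the measure of the domain of $\tF^n$ then decays exponentially.
H\"older's inequality and~\eqref{e:tilde} give $\HD(J(\tF))<h$, as in part~1, which is false.
Hence $\mu(V^{\tc}\setminus J(\tF))=0$, and in particular $\mu(\Jcon)>0$.
Now Q2 gives the uniqueness in Theorem~\ref{t:B} and all of Theorem~\ref{t:A}, except for the dimension of $\mu$.

\partn{3}
Consider the tower of height $R$ over $\tF|_{J(\tF)}$, with reference measure $\mu$.
The Jacobian $|\tF'|^h$ satisfies the condition in Q4, by Koebe's theorem and the expansion of $\tF$.
The values of $R$ have greatest common divisor~$1$, by Lemma~\ref{l:gcd}.
By~\eqref{e:tilde},
$$\mu\{R\ge n\}\le C\sum_{m_W\ge n}(\diam W)^h\le C\,\Theta(n)^{h-\ta},$$
where $W$ runs over components of $\tD$.
So Q4 applies with $a=\frac12$, and with every $a$ for which $\Shr(a)$ holds.

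Let $\nu$ be the image of the invariant measure of the tower under $(z,n)\mapsto f^n(z)$.
It is invariant and mixing.
It is absolutely continuous, because preimages of $\mu$-null sets are $\mu$-null.
Its density is bounded below on $V^{\tc}$.
As some iterate of $V^{\tc}$ contains $J$, invariance shows that the density is bounded below on $J$.
This proves Theorem~\ref{t:B}.

For $x,y$ in a component $W$ of $\tD$ and $0\le n<m_W$, Koebe's theorem gives $\dist(f^n(x),f^n(y))\le C\dist(\tF(x),\tF(y))$.
So Lipschitz functions lift to Lipschitz functions on the tower, and~\eqref{e:mixing} follows from Q4.
Let $\mathcal L$ be the transfer operator of $(f,\nu)$, and let $\psi$ be Lipschitz with zero mean.
Then $\|\mathcal L^n\psi\|_1\le Ce^{-\gamma\sqrt n}$ and $\|\mathcal L^n\psi\|_\infty\le\|\psi\|_\infty$.
Hence $\sum_n\|\mathcal L^n\psi\|_2<\infty$, and Gordin's theorem~\cite{Gor} completes the proof of Theorem~\ref{t:C}.

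\partn{4}
The map $\tF$ has an ergodic invariant measure whose density with respect to $\mu|_{J(\tF)}$ is bounded above and below.
The function $\ln|\tF'|\le R\ln M$ is integrable, with positive integral.
So for almost every $x$ the numbers $\rho_n=|(\tF^n)'(x)|^{-1}$ satisfy $\ln\rho_{n+1}/\ln\rho_n\to1$.
By Koebe's theorem and conformality, $\mu(B(x,C^{-1}\rho_n))$ is comparable to $\rho_n^h$.
Thus $\mu$ has pointwise dimension $h$ on a set of positive measure, and $\HD(\mu)=h=\HD(J)$. \qed

\subsection{Proof of Theorem~\ref{t:D}}\label{ss:converse}
Here no shrinking is assumed.
Let $\nu$ be the invariant measure, $\mu$ the conformal measure and $t$ its exponent.
Let $Z_n$ be the set of critical values of $f^n$, so that $\#Z_n\le Cn$.
For a point $z\notin Z_n$ and a path $\Gamma$ put
$$\delta_n(z)=\min\{\dist(z,Z_n),r_K\},\quad
u_n(z)=-\min_{f^n(w)=z}\ln|(f^n)'(w)|,\quad
\ell_n(\Gamma)=\int_\Gamma\frac{|dz|}{\delta_n(z)}.$$
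By Koebe's theorem, $u_n$ varies along $\Gamma$ by at most $C(1+\ell_n(\Gamma))$.

\begin{lemm}\label{l:paths}
Let $\varrho\le r_K$ and $\eta\in(0,\frac12]$.
\begin{enumerate}
\item[1.] Given a center, every subinterval of $[0,\varrho]$ of length $\eta\varrho$ contains the radius of a circle with $\ell_n\le C\sqrt n/\eta$ on which $\delta_n\ge\eta\varrho/(Cn)$.
\item[2.] If $\delta_n(y)\ge\eta\varrho$, then some geodesic segment of length $\varrho$ starting at $y$ has $\ell_n\le C\sqrt n\ln(1/\eta)$.
\end{enumerate}
\end{lemm}
\begin{proof}
The area integral of $1/\delta_n$ over a ball of radius $\varrho$ is at most $C\varrho\sqrt n$.
Indeed, the region where $\delta_n\ge\varrho/\sqrt n$ contributes at most this much, and each disc of radius $\varrho/\sqrt n$ about a point of $Z_n$ contributes at most $C\varrho/\sqrt n$.
For part~1, discard the radii whose circles pass within $\eta\varrho/(Cn)$ of $Z_n$, and average over the others.
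For part~2, average over directions.
The initial piece of length $\eta\varrho/2$ contributes at most~$1$.
Each of the $O(\ln(1/\eta))$ remaining dyadic annuli about $y$ contributes at most $C\sqrt n$ on average.
\end{proof}

\partn{1}
The support of $\mu$ is $J$.
So we can fix $r\le r_K/10$ such that $\nu(J\setminus B(x,r))$ is bounded below for $x\in J$.
Let $y\in J$ and $\rho\le\min\{r,\delta_n(y)\}$.
Let $\phi$ be an inverse branch of $f^n$ on $B(y,\rho)$, and put $\lambda=|\phi'(y)|$.
By Koebe's theorem there is a function $\psi\ge0$ supported in $\phi(B(y,\rho))$, equal to~$1$ on $\phi(B(y,\rho/C))$, with $\|\psi\|_{\mathrm{Lip}}\le C/(\rho\lambda)$.
Let $\varphi$ be the indicator function of $J\setminus B(y,\rho)$.
Then $(\varphi\circ f^n)\psi=0$ and $\int\psi\,d\nu\ge C^{-1}\lambda^t\mu(B(y,\rho/C))$.
So~\eqref{e:mixing} gives
\begin{equation}\label{e:test}
e^{(1+t)u_n(y)}\,\rho\,\mu(B(y,\rho/C))\le C\exp(-\gamma n^a).
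\end{equation}

\partn{2}
\emph{There is $\gamma_1>0$ such that, for large $n$ and all $x\in J$, some circle centered at $x$ with radius in $[r/2,r]$ satisfies $\delta_n\ge n^{-2}$ and $u_n\le-\gamma_1n^a$ at each of its points.}

Choose finitely many Cantor sets in $J$ of positive dimension, each invariant and uniformly expanding under an iterate of $f$, so that every ball $B(x,r/4)$ with $x\in J$ contains one of them.
For $y$ in these sets we have $\mu(B(y,\rho))\ge C^{-1}\rho^t$, by conformality.
If $K$ is a large constant, none of them is covered by $\#Z_n$ balls of radius $n^{-K}$ for large $n$.
So one of them contains a point $y\in B(x,r/4)$ with $\delta_n(y)\ge n^{-K}$.
By~\eqref{e:test}, $u_n(y)\le-\gamma n^a/(1+t)+C\ln n$.
Take a circle from part~1 of Lemma~\ref{l:paths}, and reach it from $y$ by a segment from part~2.
Along these paths $u_n$ varies by at most $C\sqrt n\ln n=o(n^a)$.

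\partn{3}
Let $s>0$ be small; the constants below do not depend on $s$.
Fix $x\in J$, and put $s_n=s(1+\frac1{n+1})$.
Let $p$ be least such that $f^p(B(x,s_p))\not\subset B(f^p(x),r)$.
It exists by Montel's theorem, and $p\ge\ln(r/2s)/\ln M$ is large.
By minimality and Cauchy's estimate, $|(f^p)'|\le Cp^2/s$ on $B(x,(s_{p-1}+s_p)/2)$.

Let $m\ge1$ and $n=p+m$.
Some $z\in B(x,s_p)$ is mapped by $f^p$ into the circle given by part~2 for $f^p(x)$ and $n$.
By the chain rule, and since $f^p(Z_m)\subset Z_n$,
$$u_m(z)\le-\gamma_1n^a+\ln(Cp^2/s)\quad\text{and}\quad\delta_m(z)\ge s/(Cn^4).$$
For each $j\ge1$, Lemma~\ref{l:paths} gives a radius $\rho_j$ between $s(2+\frac1{j+1})$ and $s(2+\frac1j)$ such that the circle $\Gamma_j=\partial B(x,\rho_j)$ has $\ell_{2^j}(\Gamma_j)\le Cj^22^{j/2}$.
Let $j=j(m)$ satisfy $2^{j-1}\le m<2^j$.
Joining $z$ to $\Gamma_j$ by a segment from the same lemma, we get
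$$u_m\le-\gamma_1n^a+\ln(1/s)+C\sqrt n\ln^2n\quad\text{on }\Gamma_j.$$
So if $s$ is small, each lift of one turn of $\Gamma_j$ by $f^m$ has length at most $\exp(-\gamma_1n^a/2)$.

\partn{4}
We show by induction on $m$ that each pull-back $W$ of $B(x,\rho_{j(m)})$ of order $m$ has diameter at most $\exp(-\gamma_1(p+m)^a/4)$.
The radii $\rho_j$ do not increase and $p$ is large, so the induction hypothesis lets us apply Lemma~\ref{l:degree} to $W$.
Thus $W$ is small and simply-connected, and its boundary consists of at most $\exp(C\sqrt m)$ lifts of $\Gamma_{j(m)}$.
Hence $\diam W\le\exp(C\sqrt m-\gamma_1(p+m)^a/2)$, which completes the induction.
Since $\rho_j\ge2s$, condition $\Shr(a)$ holds with $r_0=2s$. \qed

\section{Examples}\label{s:examples}
This section is devoted to Theorem~\ref{t:E}.
In \S\ref{ss:words} we read the rate of shrinking from the itinerary of the critical point.
In \S\S\ref{ss:perturb} and~\ref{ss:jump} we describe one step of an inductive construction, which is completed in \S\ref{ss:proofE}.

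We use the Euclidean metric, and write $D(z,r)$ for discs.
This changes the estimates involving conformal measures only by bounded factors.
Fix a large $R$, put $B=D(0,R)$, and for $v\in(0,2)$ let
$$f_v(z)=1+(1-z^2)(R^2z^2+v-1).$$
This polynomial is even, with $f_v(0)=v$, $f_v(\pm1)=1$ and $f_v'(1)=-2(R^2+v-1)$.
The set $f_v^{-1}(B)$ has three components, $U_0\subset D(0,\frac18)$ and $U_\pm\subset D(\pm1,\frac18)$.
The map $f_v$ has degree~$2$ on $U_0$, and it is univalent on $U_\pm$, where $|f_v'|\ge R^2$.
The two nonzero finite critical points escape to infinity.

The \emph{itinerary} of a point records the symbol $0$ for each visit to $U_0$, and the symbol $1$ for each visit to $U_\pm$.
Let $P_n(x)$ be the pull-back of $B$ of order $n$ containing $x$.
All its points share the first $n$ symbols.
We call $v$ \emph{terminal} if an iterate of $f_v$ sends $0$ to $1$.
Then $f_v$ is subhyperbolic, so Theorem~\ref{t:A} applies to it, and we put $h(v)=\HD(J(f_v))$.

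\subsection{Itineraries and shrinking}\label{ss:words}
Let $\theta\in(0,1]$ and $C_0\ge2$.
Consider positive integers $T_k$ and $q_k$ with $T_1=q_1=1$ and
\begin{equation}\label{e:admissible}
T_{k+1}\ge2q_kT_k,\qquad T_{k+1}^\theta\ge2^{q_1+\dots+q_k},\qquad2^{q_k}\le C_0T_k^\theta.
\end{equation}
Define words $w_k$ of length $T_k$ by $w_1=0$ and $w_{k+1}=w_k^{q_k}1^{T_{k+1}-q_kT_k}$.
Let $w_\infty$ be their limit.
In a word $w_k^{q_k}1^s$ with $s\ge1$, the final run of $1$'s is longer than every other run.
As the word starts with $0$, it is \emph{unbordered}: no nonempty proper prefix is also a suffix.

\begin{prop}\label{p:words}
If the itinerary of $0$ under $f_v$ is $w_\infty$, then for every non-escaping point $x$,
$$\diam P_{n+1}(x)\le C\exp\left(-\ln(R/2)\Bigl(\frac n{32C_0}\Bigr)^{1/(1+\theta)}\right).$$
\end{prop}
\begin{proof}
\partn{1}
Let $x_0x_1\ldots$ be the itinerary of $x$.
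A \emph{match at $j$} is a nonempty suffix of $x_0\ldots x_{j-1}$ that is a prefix of the itinerary of $0$.
Let $b_j$ be the number of matches at $j$.
If $0\in f_v^i(P_j(x))$ with $i<j$, then $x_i\ldots x_{j-1}$ is a match.
So $f_v^j\colon P_j(x)\to B$ has degree at most $2^{b_j}$.
Its critical values lie in $D(0,2)$.
Thus the preimage in $P_j(x)$ of $\{2<|z|<R\}$ is an annulus surrounding $P_{j+1}(x)$, of modulus at least $2^{-b_j}\ln(R/2)$.
Here the modulus of a round annulus is the logarithm of the ratio of its radii.
By Gr\"otzsch's inequality,
\begin{equation}\label{e:moduli}
\diam P_{n+1}(x)\le C(R/2)^{-X},\quad\text{where }X=\sum_{j=1}^n2^{-b_j}.
\end{equation}

\partn{2}
Occurrences of $w_i$ in a word cannot overlap, so $w_{i+1}$ contains exactly $q_i$ of them.
The matches at $j$ with length in $[T_i,T_{i+1})$ all start with $w_i$, and they are suffixes of a single prefix of $w_{i+1}$.
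So there are at most $q_i$ of them.

If $w_2$ does not occur in $x_0\ldots x_{n-1}$, then $X\ge n/2$ and we are done.
Otherwise let $k\ge2$ be largest such that $w_k$ occurs.
All matches are then shorter than $T_{k+1}$.
Each occurrence of $w_k$ has at least $T_k/2$ positions $j$ at which $x_0\ldots x_{j-1}$ ends with a prefix of $w_k$ of the form $w_{k-1}^{q_{k-1}}1^s$, with $s\ge1$.
As these words are unbordered, this is the only match at $j$ of length at most $T_k$.
So $b_j\le1+q_k$ at these positions.
In the first occurrence of $w_k$ there are no longer matches, so there $b_j=1$.
Therefore $X\ge T_k/4$.

Call $j$ \emph{exposed} if an occurrence of $w_k$ ends in $(j-T_k,j]$.
If at least $n/2$ positions are exposed, then $w_k$ occurs at least $n/(2T_k)$ times.
This gives $X\ge(n/4)2^{-1-q_k}\ge n/(8C_0T_k^\theta)$.
If $j$ is not exposed, then either all matches at $j$ are shorter than $T_k$, or the longest one has the form $w_k^{q_k}1^s$ with $s\ge1$.
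In the first case $2^{b_j}\le2^{q_1+\dots+q_{k-1}}\le T_k^\theta$, and in the second $b_j=1$.
So $X\ge n/(8C_0T_k^\theta)$ holds also when at most $n/2$ positions are exposed.
The two lower bounds give $X^{1+\theta}\ge n/(32C_0)$.
\end{proof}

For $v=1$ the itinerary of $0$ is $01^\infty$, so all $b_j\le1$.
There are at most $4^n$ pull-backs of $B$ of order $n$, so~\eqref{e:moduli} gives
\begin{equation}\label{e:start}
h(1)\le2\ln4/\ln(R/2).
\end{equation}

\subsection{Perturbing a terminal parameter}\label{ss:perturb}
Let $v_*$ be a parameter for which $0$ has itinerary $w_k^{q_k}1^\infty$ and $f_{v_*}^S(0)=1$, where $S=q_kT_k+1$.
For $T>S$ put $w=w_k^{q_k}1^{T-q_kT_k}$.
Suppose that the itinerary of $0$ under $f_v$ starts with $w$.
As $w$ is unbordered, $g=f_v^T$ maps $P=P_T(0)$ onto $B$ with degree~$2$.
So $g(z)=H(z^2)$ for a conformal map $H$ onto $B$.
Put $\Lambda=H'(0)$.

\begin{lemm}\label{l:parameter}
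For all large $T$ of a suitable parity and all $q\ge2$, there is a parameter $v=v(T,q)$ with the following properties.
The itinerary of $0$ is $w^q1^\infty$.
The points $g^j(0)$ lie in $P$ for $j<q$, the numbers $\Lambda g^j(0)$ are real and non-negative for $j\le q$, and $g^q(0)=\pm1$.
As $T\to\infty$ we have, uniformly in $q$,
$$v\to v_*\quad\text{and}\quad T^{-1}\ln|\Lambda|\to\chi:=\ln|f_{v_*}'(1)|\le\ln(3R^2).$$
\end{lemm}
\begin{proof}
The polynomial $v\mapsto f_v^S(0)-1$ equals $-1$ at $v=0$.
So it is nonzero, with constant sign, just to the right of $v_*$.
The inverse branch $\psi_v\colon B\to U_+$ reverses the real line, and its iterates converge to $1$.
So for large $T$ of a suitable parity there is a first $v'>v_*$ at which $f_v^S(0)=\psi_v^{T-S}(-1)$, and $v'\to v_*$.
For $v\in[v_*,v']$ we have $f_v^S(0)\in\psi_v^{T-S}([-1,1])$.
Hence the itinerary of $0$ starts with $w$, and $g(0)$ moves within $[-1,1]$ from $1$ to $-1$.
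The limit of $T^{-1}\ln|\Lambda|$ follows from $\Lambda=(R^2-v+1)(f_v^{T-1})'(v)$.

The sign $\epsilon$ of $\Lambda$ is constant on $[v_*,v']$.
The map $g_+=\epsilon g$ is conjugate to $g$ by $z\mapsto\epsilon z$, and is increasing on the positive part of $P$.
Let $y(v)\in P\cap[0,1)$ satisfy $g_+(y(v))=1$.
There is a parameter interval, starting at a point where $g(0)=0$, on which $g_+(0)$ goes from $0$ to $1$ within $[0,1]$.
Suppose that on such an interval $g_+^j(0)\in[0,y(v)]$ for $j<q$, and that $g_+^q(0)$ goes from $0$ to $1$ within $[0,1]$.
Cutting the interval at the first parameter where $g_+^q(0)=y(v)$ gives the same statement for $q+1$.
We let $v(T,q)$ be the last point of the $q$-th interval.
\end{proof}

As $R$ is large, Koebe's theorem for $H^{-1}$ gives $P\supset D(0,3|\Lambda|^{-1/2})$.
It also gives, for $y\in P$ with $|g(y)|\le2$,
\begin{equation}\label{e:quadratic}
\tfrac12|\Lambda||y|^2\le|g(y)-g(0)|\le2|\Lambda||y|^2,\qquad
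|\Lambda||y|\le|g'(y)|\le4|\Lambda||y|.
\end{equation}
Put $\hg(\zeta)=\Lambda g(\zeta/\Lambda)$ and $u=\hg(0)\ge0$.
Then $\hg(\zeta)-u\to\zeta^2$ locally uniformly as $T\to\infty$.
The points $\zeta_j=\hg^j(0)$ satisfy $\zeta_q=|\Lambda|$ and $\frac12\zeta_j^2\le\zeta_{j+1}-u\le2\zeta_j^2$.
In particular,
\begin{equation}\label{e:u}
u\le2\exp(2^{1-q}\ln|\Lambda|).
\end{equation}

\subsection{A jump of dimension}\label{ss:jump}
We first describe limits of conformal measures.

\begin{lemm}\label{l:atoms}
Let $v_i\to v_*$, and let $\mu_i$ be a conformal measure of $f_{v_i}$ of exponent $t_i\to t>h(v_*)$.
Then every weak limit $\mu$ of the $\mu_i$ is carried by the backward orbit of $0$ under $f_{v_*}$, and $\mu(\{0\})>0$.
\end{lemm}
\begin{proof}
The measure $\mu$ lives on the filled Julia set of $f_{v_*}$, which equals its Julia set.
It is conformal away from $0$.
So it has no atom at the repelling fixed point $1$, hence none at $f_{v_*}(0)$, and it is conformal.
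By Q2, $\mu(\Jcon)=0$.
An orbit in the Julia set either accumulates outside the finite postcritical set or lands on $1$.
So every point outside the backward orbit of $0$ is conical.
Thus $\mu$ has an atom on this backward orbit, and by conformality it has one at $0$.
\end{proof}

Let $p_u(\zeta)=\zeta^2+u$ and $G(u)=\lim_j2^{-j}\ln^+p_u^j(0)$.
The function $G$ vanishes on $[0,\frac14]$, is strictly increasing on $[\frac14,\infty)$, and $G(100)>2$.
For $u>\frac14$ the dimension $d(u)=\HD(J(p_u))$ is positive and continuous~\cite{Ru}, and it tends to $0$ as $u\to\infty$.

\begin{lemm}\label{l:jump}
Let $u_*\ge100$ satisfy $d(u_*)>h(v_*)$.
For large $q$, choose $T$ of the right parity with $|T-2^qG(u_*)/\chi|\le1$, and put $v=v(T,q)$.
Then $h(v)\to d(u_*)$ as $q\to\infty$.
\end{lemm}
\begin{proof}
\partn{1}
We have $2^{-q}\ln|\Lambda|\to G(u_*)$, so $u$ is bounded by~\eqref{e:u}.
Hence $|\ln^+\zeta_{j+1}-2\ln^+\zeta_j|\le C$, and therefore $|2^{-q}\ln|\Lambda|-2^{-j}\ln^+\zeta_j|\le C2^{-j}$ for $j\le q$.
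So every limit point of $u$ has the same value of $G$ as $u_*$, and $u\to u_*$.

On $\Delta=D(0,u_*/2)$ the map $\hg$ has two univalent inverse branches.
They send $\Delta$ well inside itself and converge to those of $p_{u_*}$.
The dimension of their limit set tends to $d(u_*)$, so $\liminf h(v)\ge d(u_*)$.
Suppose that $t=h(v)$ tends to a limit larger than $d(u_*)$ along a subsequence.
Let $\mu_v$ be the non-atomic conformal measure of $f_v$, of exponent $t$.
We will contradict Lemma~\ref{l:atoms}.

\partn{2}
We first show that $\mu_v(P)\to0$.
By Bowen's formula for $p_{u_*}$, there is $n$ such that the sum of $\sup_\Delta|\phi'|^t$ over the branches $\phi$ of $\hg^{-n}$ is less than $\frac12$ for large $q$.
So these sums decay exponentially in $n$, uniformly in $q$.
By~\eqref{e:quadratic} there is $j_0$, with $2^{j_0}\le C\ln|\Lambda|$, such that $g^{-j_0}(D(0,2))\subset\Lambda^{-1}\Delta$.
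It follows that the points that stay in $P$ under $g$ form a null set, and that
\begin{equation}\label{e:trap}
\mu_v(P)\le C\int_{J\setminus P}\ \sum_{j=1}^{j_0}\ \sum_{g^j(y)=z}|(g^j)'(y)|^{-t}\,d\mu_v(z).
\end{equation}
We claim that in this sum
\begin{equation}\label{e:branch}
|(g^j)'(y)|^{-1}\le C|\Lambda|^{-1/4}|z^2-1|^{-1/2}.
\end{equation}

The critical values of the iterates of $g$ are $g^q(0)=\pm1$ and the points $g^i(0)$ with $0<i<q$.
By~\eqref{e:quadratic} the latter have modulus at most $2|\Lambda|^{-1/2}$, so they are at distance at least $|\Lambda|^{-1/2}$ from $z$.
For $j=1$ the claim now follows from~\eqref{e:quadratic}.
For $j\ge2$ we have $g^{-j}(D(0,2))\subset D(0,C|\Lambda|^{-3/4})$, again by~\eqref{e:quadratic}.
If $z\in U_0$, apply Cauchy's estimate on $D(z,|\Lambda|^{-1/2})$.
If $z\in U_\pm$, note that $g^j$ has local degree at most~$2$.
So on $D(\pm1,\frac12)$ each branch of $g^{-j}$ is a holomorphic function of $\sqrt{z\mp1}$, and Cauchy's estimate in this variable gives~\eqref{e:branch}.

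The fixed point $1$ is repelling and is not an atom, so $\mu_v(D(\pm1,r))\le Cr^t$.
Hence the integral of $|z^2-1|^{-t/2}$ is bounded.
By~\eqref{e:trap}, $\mu_v(P)\le C|\Lambda|^{-t/4}\ln|\Lambda|\to0$.

\partn{3}
For $S\le j<T$ the map $f_v^j\colon P_j(0)\to B$ has degree~$2$, and its critical value is in $U_+$.
It sends $J\cap P_j(0)\setminus P_{j+1}(0)$ into $U_0\cup U_-$.
Its quadratic coefficient at $0$ has modulus at least $C^{-1}R^{2(j-S)}$.
By the analogue of~\eqref{e:quadratic}, its derivative on that set is at least $C^{-1}R^{j-S}$.
So for every fixed $m\ge S$,
$$\mu_v(P_m(0))\le\mu_v(P)+C\sum_{j\ge m}R^{-(j-S)t}.$$
For $v$ near $v_*$ the set $P_m(0)$ contains a fixed neighborhood of $0$.
So no weak limit of the $\mu_v$ has an atom at $0$.
This contradicts Lemma~\ref{l:atoms}.
\end{proof}

\subsection{Proof of Theorem~\ref{t:E}}\label{ss:proofE}
In both parts we start with $v_1=1$.
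Given $v_k$, we choose a compact interval $I_k\subset I_{k-1}$ of length at most $1/k$, with $v_k$ in its interior, on which the itinerary of $0$ starts with $w_k$.
We then apply Lemma~\ref{l:parameter} to $v_*=v_k$, and put $v_{k+1}=v(T_{k+1},q_{k+1})$.
We take $T_{k+1}$ so large that $v_{k+1}$ is interior to $I_k$ and the first two inequalities of~\eqref{e:admissible} hold.
For the common point $v_\infty$ of the intervals, the itinerary of $0$ is $w_\infty$.
Proposition~\ref{p:words} then bounds $\Theta$, since small balls centered in the Julia set lie in $B$.
It also shows that the Julia set equals the filled Julia set.

\partn{Part 1}
Take $\theta=1$ and $C_0=\ln(3R^2)$.
Choose $R$ so large that $\ln(R/2)\ge A\sqrt{32C_0}$ and, using~\eqref{e:start}, that $h(1)<d(100)$.
Suppose that $h(v_k)<d(100)$.
Choose $u_*>100$ and $t_k$ with
$$h(v_k)<t_k<d(u_*)<d(100).$$

Let $E_k(v)$ be the set of points $x$ such that, for some $n\ge k$, more than $(1-\frac1k)n$ of the points $x,\dots,f_v^{n-1}(x)$ lie in $D(1,\frac14)$.
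This condition is open in $(v,x)$, and $E_k(v_k)$ contains the backward orbit of $0$.
By Lemma~\ref{l:atoms} and compactness, we can take $I_k$ so small that
\begin{equation}\label{e:Ek}
\mu(E_k(v))>1-1/k
\end{equation}
for every $v\in I_k$ and every conformal measure $\mu$ of $f_v$ with exponent in $[t_k,k]$.

Choose $T_{k+1}$ and $q_{k+1}$ as in Lemma~\ref{l:jump}, so large that $t_k<h(v_{k+1})<d(100)$.
As $G(u_*)>2$, we have $2^{q_{k+1}}\le C_0T_{k+1}$.
Uniformly expanding sets persist under perturbation, with continuously varying dimension.
So we can take $I_{k+1}$ so small that the hyperbolic dimension exceeds $t_k$ throughout it.

By Proposition~\ref{p:words}, the map $f_{v_\infty}$ satisfies $\Theta(n)\le C\exp(-A\sqrt n)$.
Let $\mu$ be any of its conformal measures.
By Q1 the exponent of $\mu$ exceeds every $t_k$, so~\eqref{e:Ek} holds for all large $k$.
The sets $E_k(v_\infty)$ decrease, so $\mu$-almost every orbit visits $D(1,\frac14)$ with upper frequency~$1$.
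If $\nu\ll\mu$ were an invariant probability measure, Birkhoff's theorem would give $\nu(U_+)=1$.
The only orbit that stays in $U_+$ is the fixed point $1$, so $\nu(\{1\})=1$.
But this point is repelling, so $\mu(\{1\})=0$, a contradiction.

\partn{Part 2}
Take $\theta=1/a-1$ and $C_0=2$.
At each step choose $T=T_{k+1}$ large and $q=q_{k+1}$ with $T^\theta\le2^q<2T^\theta$.
By Proposition~\ref{p:words}, the map $f_{v_\infty}$ satisfies $\Shr(a)$.

Put $\varrho=u+100$.
By~\eqref{e:u} we have $\ln\varrho\le CT^{1-\theta}$, with $C$ independent of $k$.
By~\eqref{e:quadratic}, the preimage of $D(0,\varrho)$ under $\hg$ lies in $D(0,2\sqrt\varrho)$, and $|\hg'|\le\varrho$ on it.
So each pull-back of $D(0,\varrho/|\Lambda|)$ by $g^{2^q}$ has diameter at least $\varrho^{-2^q}/|\Lambda|\ge e^{-CT}$.
Put $n_k=2^qT$, so that $n_k^a\ge T$.
For large $T$ we have $\varrho/|\Lambda|<1/k$.
Thus $D(0,1/k)$ has a pull-back by $f_{v_{k+1}}^{n_k}$ of diameter greater than $\exp(-Cn_k^a)$.
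This is an open condition on the parameter, and we require it on $I_{k+1}$.
It then holds at $v_\infty$ for every $k$.
So $\Shr(b)$ fails for every $b>a$, whatever the choice of $r_0$. \qed

\end{document}
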